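# Rational Models for Knot Spaces and Poincaré Duality Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a simply connected closed smooth manifold of dimension $\geq 4$. We determine the rational homotopy type of the knot space $\mathrm{Emb}(S^1,M)$. It is modeled by an explicit algebra of finite type built from any Poincaré duality model of $M$, so it depends only on the rational homotopy type of $M$. We also construct a multiplicative variant of Moriya's spectral sequence. It needs no condition on the Euler number, and it degenerates rationally when $M$ is formal. The main step is a vanishing theorem for equivariant configuration space integrals.

## 1. Introduction

Sinha's cosimplicial model [Si2] reduces the study of knots in dimension $\geq4$ to configuration spaces. Lambrechts, Turchin and Volić [LTV] used it to compute the rational homology of long knots in $\mathbb R^d$. For a simply connected closed manifold $M$, Moriya [Mo, Theorem 1.2] derived from it a spectral sequence converging to $H^*(\mathrm{Emb}(S^1,M))$. Its $E_2$-page is determined by the ring $H^*(M)$ if this ring is free over the coefficients and $\chi(M)$ is zero or invertible. The products and higher differentials were left open, and the latter are nonzero already for odd spheres [Mo, Proposition 7.2]. Here we compute the abutment itself over $\mathbb Q$, together with the whole rational homotopy type.

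Throughout, $M$ is a simply connected closed oriented smooth manifold of dimension $d\geq4$, and $\widehat M$ is its unit tangent bundle. The ring $\Bbbk$ is a subring of $\mathbb Q$ or a prime field.

A *Poincaré algebra* is a commutative dg algebra $A$, free of finite rank, with $A^0=\Bbbk$, $A^1=0$, and a chain map $\varepsilon:A\to\Bbbk[-d]$ for which $\varepsilon(ab)$ is a perfect pairing. Every $M$ has such a model over $\mathbb Q$ [LS1]. The *diagonal class* $\Delta\in A\otimes A$ is the cocycle characterized by
$$(\varepsilon\otimes1)\big(\Delta\cdot(a\otimes1)\big)=a. \tag{1.1}$$
Write $a_i$ for $a$ placed in the $i$-th tensor factor, and $\mu$ for the product of $A$. Put
$$\mathcal K_n(A)=A^{\otimes (n+1)}\otimes\Lambda(y_i,\ g_{ij}\mid 0\le i, j\le n,\ i\neq j)/\mathcal I,\qquad |y_i|=|g_{ij}|=d-1,$$
where $\mathcal I$ is generated by
$$g_{ij}-(-1)^dg_{ji},\quad g_{ij}^2,\quad y_i^2,\quad (a_i-a_j)g_{ij},\quad g_{ij}g_{jk}+g_{jk}g_{ki}+g_{ki}g_{ij}.$$
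The differential extends that of $A$ by $\mathrm dg_{ij}=\Delta_{ij}$ and $\mathrm dy_i=\mu(\Delta)_i$.

These algebras form a simplicial object. The $i$-th face identifies the indices $i$ and $i+1$ modulo $n+1$ and sends $g_{i,i+1}$ to the generator $y$ of the merged index. For $i=n$ the merged index is $0$. A degeneracy inserts an unused index. Let $\mathcal K(A)$ be the normalized total complex, with the shuffle product. It is finite-dimensional in each degree.

**Theorem 1.1** (Section 6). *Let $A$ be any Poincaré algebra which is a rational model of $M$. Then $\mathcal K(A)$ is a rational model of the nilpotent space $\mathrm{Emb}(S^1,M)$. In particular, the rational homotopy type of $\mathrm{Emb}(S^1,M)$ depends only on that of $M$.*

Give $a\in H^l(M)$ the bidegree $(0,l)$, give $g_{ij}$ and $y_i$ the bidegree $(-1,d)$, and let simplicial degree $n$ contribute $(-n,0)$.

**Theorem 1.2** (Sections 3 and 6). *Suppose that $H=H^*(M;\Bbbk)$ is free.*

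1. *There is a multiplicative spectral sequence $E_2=H(\mathcal K(H))\Rightarrow H^*(\mathrm{Emb}(S^1,M);\Bbbk)$.*
2. *If $\Bbbk=\mathbb Q$ and $M$ is formal, it degenerates at $E_2$, and the abutment is isomorphic to $H(\mathcal K(H))$ as an algebra.*

This is not Moriya's spectral sequence. We place $y_i$ in a different filtration, so the term $g_{i,i+1}\mapsto y_i$ becomes part of $d_1$.

**Corollary 1.3** (Section 7). *For $d=4$, the Betti numbers of $\mathrm{Emb}(S^1,M)$ and the ranks of its homotopy groups depend only on $b=b_2(M)$. If $b\ge1$, the second Betti number is $\binom{b+1}2$.*

The fundamental group in this case was found by Kosanović [Ko].

Omitting the $y_i$ and using an index set $U$ gives the algebra $G_A(U)$ of Lambrechts and Stanley [LS2]. Idrissi [Id1] proved that it is a real model of the configuration space $\mathrm{Conf}_U(M)$, and Campos and Willwacher [CW] independently proved real homotopy invariance. Our proof also gives the rational statement.

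**Theorem 1.4** (Section 6). *For $A$ as in Theorem 1.1, $G_A(U)$ is a rational model of $\mathrm{Conf}_U(M)$.*

The closest earlier results assume that $M$ is parallelized. Under that assumption, Willwacher [Wi] constructed rational models of configuration spaces with their operadic action. Abramyan [Ab] then described by hairy graphs a rationalized embedding tower for embeddings with trivialized derivative. Without a parallelization the cofaces involve the tangent bundle, and Pontryagin classes could contribute to them. Most of our work goes into showing that they do not.

We do not determine the differentials in positive characteristic, and we do not prove integral homotopy invariance. The latter is open for configuration spaces as well; see [Id2] for partial results.

We now outline the proof. The graph algebras of Section 4, and the degree count which trivializes their augmentations, follow [LV, CW, Id1]. In Section 5 we integrate graphs using equivariant propagators, an idea of Khoroshkin and Willwacher [KW]. We take the propagator from the Mathai–Quillen form [MQ], so that all boundary terms become Euler forms which can be computed exactly. The non-equivariant form of this computation is related to work of Balduf and Gaiotto [BG] and Balduf and Hu [BH]. This gives a model over $\mathbb R$. Section 6 descends it to $\mathbb Q$ by Sullivan's method [Su].

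## 2. Preliminaries

### 2.1. Notations and terminologies

A CDGA is a $\mathbb Z$-graded commutative dg algebra. An *equivalence* is a zigzag of quasi-isomorphisms. We write $\Lambda$ for the free graded commutative algebra and $\pm$ for Koszul or orientation signs. Fiber integrals use the fiber-first convention.

For $u\in U$ and $U'=U\setminus u$, the usual basis of forests gives an isomorphism [LS2]
$$G_A(U)\cong G_A(U')\otimes\Big(A\oplus\bigoplus_{v\in U'}\Bbbk\, g_{vu}\Big).\tag{2.1}$$
In a nondegenerate monomial of $\mathcal K_n(A)$, each index $i\ge1$ lies on an edge of the forest or carries a factor of degree $\geq2$. Its total degree is therefore at least $3n/2-n=n/2$. Hence $\mathcal K(A)$ is connected and of finite type.

In characteristic zero, the normalized total complex of a simplicial CDGA, with the shuffle product, is its homotopy colimit. By cofinality, this homotopy colimit depends only on the underlying semisimplicial object.

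### 2.2. Sinha's cosimplicial model

Fix a metric on $M$. Let $C_V$ be the Axelrod–Singer compactification of $\mathrm{Conf}_V(M)$, and let $F_V$ be that of $\mathrm{Conf}_V(\mathbb R^d)$ modulo translations and dilations [Si1]. Both are compact manifolds with corners. The face $\partial_SC_V$, where the points of $S$ collide, is a bundle over $C_{V/S}$ with fiber $F_S$. Let $\widehat C_n$ be the pullback of $C_{[n]}\to M^{n+1}\leftarrow\widehat M^{n+1}$.

Sinha's space $\mathcal C^n$ is obtained from $\widehat C_n$ by forgetting relative rates of collision. The map $\widehat C_n\to\mathcal C^n$ is a homotopy equivalence, also locally over $M^{n+1}$ [Si1]. Cofaces double a point along its vector, and codegeneracies forget a point. We use two facts.

* **(S1)** $\mathrm{Emb}(S^1,M)\simeq\operatorname{holim}\mathcal C^\bullet$, and the map to the $n$-th partial homotopy limit is $(n-1)(d-3)$-connected [Mo, Lemmas 2.5 and 2.9].
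* **(S2)** The direct sum total complex of $C^*(\mathcal C^\bullet;\Bbbk)$ maps quasi-isomorphically to $C^*(\mathrm{Emb}(S^1,M);\Bbbk)$ [Mo, Theorem 5.16].

The knot space is connected by general position. Each partial limit is a finite homotopy limit of simply connected spaces of finite type. So by (S1) the knot space is nilpotent and of finite type.

An injection $\theta:[k]\to[n]$ of the simplex category divides the cyclically ordered set $[n]$ into $k+1$ linearly ordered *clusters*. For an ordered set $S$, let $L_S$ be the associahedron of order-preserving configurations of $S$ on a line, modulo translations and dilations. It is a point if $|S|\le2$. Let $L_\theta$ be the product of the $L_S$ over the clusters. Inserting collinear configurations gives associative maps
$$\widehat C_k\times L_\theta\to\widehat C_n,\qquad L_\theta\times L_{\theta'}\to L_{\theta'\theta}.$$
For a chain of injections $\sigma=([n_0]\xrightarrow{\theta_1}\cdots\xrightarrow{\theta_r}[n_r])$, put
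$$L_\sigma=L_{\theta_1}\times\cdots\times L_{\theta_r},\qquad X_\sigma=\widehat C_{n_0}\times L_\sigma .$$
The first face operator on chains acts by insertion, the inner ones by composition, and the last by projection. Thus $X$ is a diagram on the opposite of the category of simplices of the nerve. The maps $X_\sigma\to\mathcal C^{n_0}$ are natural homotopy equivalences.

The functor $\sigma\mapsto[n_0]$ is an $\infty$-categorical localization [Ci, Proposition 7.3.15]. Hence **an equivalence between the pullbacks of two semisimplicial CDGAs to chains comes from an equivalence of semisimplicial CDGAs.**

### 2.3. Fiber integrals near the boundary

Fiber integrals along forgetful maps need not be smooth at the boundary, so we enlarge the de Rham algebra. Let $(t_1,\dots,t_k,u)$ be a chart of a compact manifold with corners $X$. Put $T_j=-\log t_j$, and let $\iota_j$ be contraction with $\partial/\partial T_j$.

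A smooth form $\alpha$ on the interior is *bounded* if, near each point of $X$, its coefficients in the coordinates $(T,u)$ have bounded derivatives of all orders. It is *admissible* if moreover all $t_j^{-c}\iota_j\alpha$ and $t_j^{-c}\iota_j\mathrm d\alpha$ are bounded for some $c>0$. Let $\mathcal A(X)$ be the CDGA of admissible forms.

**Lemma 2.1.**

1. *The inclusion $\Omega(X)\subset\mathcal A(X)$ is a quasi-isomorphism. Admissible forms restrict to faces. They also pull back along smooth maps under which each $t_j$ becomes a positive function times a monomial in boundary coordinates. These operations are functorial.*
2. *The fiber integrals $\int_I$ along $C_{V\sqcup I}\to C_V$ and $F_{V\sqcup I}\to F_V$ preserve admissibility, and*
$$\Big(\int_I\alpha\Big)\Big|_{\partial_S}=\sum_{I=I'\sqcup I''}\pm\int_{I'}\int_{I''}\alpha|_{\partial_{S\sqcup I''}}.\tag{2.2}$$
*Here $I''$ is integrated along $F_{S\sqcup I''}\to F_S$.*

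*Proof.* (1) Suppose $t_j$ pulls back to $h_j\prod_a s_a^{m_{aj}}$. Then $s_a\partial_{s_a}$ maps to $\sum_jm_{aj}t_j\partial_{t_j}$ plus $s_a$ times a bounded vector field, and $s_a$ divides $t_j$ when $m_{aj}>0$. This gives independence of the chart and the pullback property.

By Cartan's formula, $\alpha$ differs from a form involving neither $T_j$ nor $\mathrm dT_j$ by $t_j^c$ times a bounded form. This defines the restriction and shows that it commutes with pullbacks.

A term which is both $O(t_i^c)$ and $O(t_j^c)$ is $O((t_it_j)^{c/2})$. Hence the homotopies $\int_{T_j}^\infty\iota_j$ preserve admissibility, and they prove the Poincaré lemma. The sheaves are fine, so the inclusion is a quasi-isomorphism.

(2) By Fubini's theorem we may take $I=\{w\}$ and work locally. Use the standard charts [Si1], normalizing each infinitesimal configuration by points other than $w$ whenever possible. The forgetful map is then a product of coordinate projections and at most one map $(t_1,t_2)\mapsto t_1t_2$. The latter occurs when both $S$ and $S\sqcup w$ collide. Projections preserve the estimates.

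For the map $T=T_1+T_2$, write $\alpha=\alpha_0+\alpha_1+\alpha_2+\alpha_{12}$. Here $\alpha_0$ involves neither variable, $\alpha_i=O(e^{-cT_i})$ involves only $T_i$, and $\alpha_{12}=O(e^{-cT})$. The fiber integral is
$$\pm\int_0^\infty\iota_1\alpha_1\ \mp\int_0^\infty\iota_2\alpha_2\ +\ O(Te^{-cT}),$$
with the same estimate for derivatives. The estimates in the other variables persist after decreasing $c$. The two main terms are the integrals over the two faces. ∎

## 3. The spectral sequence

*Proof of Theorem 1.2 (1).* Let $\pi:\mathcal C^n\to M^{n+1}$ be the projection. Sheafify the presheaf $O\mapsto C^*(\pi^{-1}O)$ of dg algebras, truncate canonically in degrees $\le j(d-1)$, and take sections of the Godement resolution. This gives an increasing multiplicative filtration $\Phi_j$ of an algebra naturally quasi-isomorphic to $C^*(\mathcal C^n)$. Cofaces and codegeneracies cover maps between powers of $M$, so they preserve it.

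The cohomology of $\Phi_j/\Phi_{j-1}$ is $H^*(M^{n+1};R^{j(d-1)}\pi_*\Bbbk)$. Locally, $\pi^{-1}O$ is equivalent to a product of Euclidean configuration spaces and $n+1$ spheres $S^{d-1}$. Totaro [To, Theorem 1] computed this Leray term for $\mathrm{Conf}_{[n]}(M)$: it is $G_H([n])$, with $\mathrm dg_{ij}=\Delta_{ij}$. The spheres add the classes $y_i$, which transgress to the Euler class. So we obtain $\mathcal K_n(H)$.

A coface restricts to the inclusion $\widehat M\to\mathrm{Conf}_2(M)$ of the boundary on the doubled pair. It therefore sends $g_{i,i+1}$ to $y_i$, and the simplicial structure is that of $\mathcal K_\bullet(H)$.

Now filter the normalized total complex by $j+n$. This filtration is multiplicative, exhaustive and bounded below, and $(E_1,d_1)=\mathcal K(H)$. The abutment is identified by (S2), multiplicatively by the Eilenberg–Zilber theorem. ∎

## 4. Graph algebras

Choose a connected Sullivan model $R$ of $M$ with a surjective quasi-isomorphism $\rho:R\to A$. Rescale $\varepsilon$ to agree with $\int_M$ on cohomology; this only rescales $g_{ij}$ and $y_i$. Lift $\Delta$ to a cocycle $\Delta\in R\otimes R$ with $\Delta_{21}=(-1)^d\Delta_{12}$, and put $E=\mu(\Delta)$. Note that $E=0$ if $d$ is odd.

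In Sections 4 and 5 we extend scalars to $\mathbb R$ and fix a corresponding quasi-isomorphism $\eta:R\to\Omega(M)$.

### 4.1. Construction

For a finite set $V$, let $\Lambda_V$ be free on generators $e_{uv}=(-1)^de_{vu}$ of degree $d-1$, for $u\ne v$. Put $\mathrm{Gr}(V)=R^{\otimes V}\otimes\Lambda_V$, with $\mathrm de_{uv}=\Delta_{uv}$. Its monomials are graphs decorated by $R$.

Collapsing $S\subset V$ to a vertex $*$ gives a map of CDGAs
$$c_S:\mathrm{Gr}(V)\to\mathrm{Gr}(V/S)\otimes\Lambda_S .$$
It multiplies the decorations in $S$ and sends the edges inside $S$ to $\Lambda_S$, where $\mathrm de_{uv}=E_*$. The *residue* $\mathrm{res}_{wv}\alpha$ is the coefficient of the first power of $e_{wv}$, moved to the left, in $c_{\{w,v\}}\alpha$.

**Definition 4.1.** Let $\mathrm{Tw}(U)$ be spanned by symbols $\int_I\alpha$, linear in $\alpha\in\mathrm{Gr}(U\sqcup I)$, up to relabeling of the *internal vertices* $I$. Here $\int_I$ is a product of graded commuting symbols $\int_w$ of degree $-d$. Set $\int_I\alpha\cdot\int_{I'}\alpha'=\pm\int_{I\sqcup I'}\alpha\alpha'$ and
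$$D\int_I\alpha=(-1)^{d|I|}\Big(\int_I\mathrm d\alpha-\sum_{\{w,v\}}\pm\int_{I\setminus w}\mathrm{res}_{wv}\alpha\Big).\tag{4.1}$$
The sum is over unordered pairs with $w\in I$, and the sign is given by $\int_I=\pm\int_{I\setminus w}\int_w$.

Residues are chain maps, and those of disjoint pairs commute. Two successive residues on three vertices vanish unless these vertices span a path with two edges, and then the two orders cancel. Thus $D^2=0$, and $\mathrm{Tw}(U)$ is a CDGA.

The algebra $B=\mathrm{Tw}(\emptyset)$ is free on connected graphs. For a map of CDGAs $Z$ from $B$ to $\mathbb R$ or $\mathbb R[t,\mathrm dt]$, let $\mathcal G_Z(U)$ be the base change of $\mathrm{Tw}(U)$ along $Z$.

Filter $\mathrm{Tw}(U)$ by the number of edges in the components meeting $U$. The graded pieces have the form $B\otimes R^{\otimes U}\otimes(\text{a complex})$. So we have:

**(F)** Tensoring with $\mathrm{Tw}(U)$ over $B\otimes R^{\otimes U}$ preserves quasi-isomorphisms.

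Let $Z_A$ be $\varepsilon\rho$ on graphs with one vertex, and zero on the other connected graphs. It is a chain map by (1.1).

**Lemma 4.2.** *There is a map of CDGAs $\mathcal G_{Z_A}(U)\to G_A(U)$ which extends $\rho$, sends $e_{uv}$ to $g_{uv}$, and kills each graph which has internal vertices and whose components all meet $U$.*

*Proof.* The differential of such a graph can have nonzero image only if the graph has a single internal vertex $w$. If $w$ is univalent, the two terms arising from its edge cancel by (1.1).

Otherwise we must show that $\sum_{v\in U}\mathrm{res}_{wv}$ kills a product of at least two elements $g_{wu}$ in $G_A(U\sqcup w)$, multiplied by a decoration. The residues descend to $G_A$, and their sum is $G_A(U)$-linear and kills the differences $g_{wu}-g_{wu'}$. By the three-term relation, the product lies in the submodule generated by these differences. ∎

### 4.2. A residue formula

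A *system* is a functor $\mathcal F$ from finite sets and injections to CDGAs, with a natural map $\mathrm{Gr}\to\mathcal F$. For $U=U'\sqcup u$ put
$$\mathcal F'(U)=\mathcal F(U')\otimes\Big(R\oplus\bigoplus_{v\in U'}\mathbb R\,e_{vu}\Big),\qquad \mathrm de_{vu}=\Delta_{vu}.\tag{4.2}$$
Call $\mathcal F$ *exact* if $H(\mathcal F(\emptyset))=\mathbb R$ and the multiplication maps $\mathcal F'(U)\to\mathcal F(U)$ are quasi-isomorphisms. By (2.1), $G_A$ is exact.

**Lemma 4.3.** *Let $Z:B\to\mathbb R$. Any map of systems from $\mathcal G=\mathcal G_Z$ to an exact system $\mathcal F$ is a quasi-isomorphism, and $\mathcal G$ is then exact.*

*Proof.* Formula (4.1) gives, for $x\in\mathcal G(U\sqcup w)$,
$$\int_wDx=(-1)^dD\int_wx+\sum_{v\in U}\mathrm{res}_{wv}x .$$
Let $x\in\mathcal G(U)$ be a cocycle, and let $x(w)$ be $x$ with $u$ renamed $w$. Applying the formula to $e_{wu}x(w)$, we see that $x$ is cohomologous to
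$$\int_w\Delta_{wu}\,x(w)-\sum_{v\in U'}\pm\, e_{vu}\,\mathrm{res}_{wv}x(w).$$
This lies in the subcomplex $\mathcal G'(U)$. So $H(\mathcal G'(U))\to H(\mathcal G(U))$ is surjective.

By induction on $|U|$, the composite $\mathcal G'(U)\to\mathcal F'(U)\to\mathcal F(U)$ is a quasi-isomorphism. It factors through $\mathcal G(U)$, and both assertions follow. ∎

### 4.3. Augmentations

Let $\lambda\in R\otimes R$ be a cocycle of degree $d-1$ with $\lambda_{21}=(-1)^d\lambda_{12}$. The substitution $e_{uv}\mapsto e_{uv}+\lambda_{uv}$ commutes with residues: for even $d$ there are no multiple edges, and for odd $d$ we have $\mu(\lambda)=0$. So it defines an automorphism $\vartheta_\lambda$ of $B$.

Two maps $B\to\mathbb R$ are *homotopic* if they are joined by a finite chain of maps to $\mathbb R[t,\mathrm dt]$.

**Lemma 4.4.** *Suppose $Z:B\to\mathbb R$ agrees with $\varepsilon\rho$ on one-vertex graphs decorated by cocycles. Then $Z\vartheta_\lambda$ is homotopic to $Z_A$ for some $\lambda$.*

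*Proof.* On connected graphs, $D$ is linear plus quadratic. So maps $B\to\mathbb R$ are Maurer–Cartan elements of a complete dg Lie algebra $\prod_k\mathfrak g_k$, where $\mathfrak g_k$ is dual to connected graphs with $k$ edges. We have $[\mathfrak g_k,\mathfrak g_l]\subset\mathfrak g_{k+l+1}$, and gauge equivalent elements are homotopic.

A gauge transformation from $\mathfrak g_0$ turns $Z$ into $Z'=Z_A+Y$ with $Y\in\prod_{k\ge1}\mathfrak g_k$. The differential twisted by $Z_A$ is $\delta_0+\delta_1$, where $\delta_0$ comes from $R$ and $\delta_1$ raises $k$ by one.

The $\delta_0$-cohomology for $k\geq1$ is dual to the complex $Q$ of connected graphs with at least one edge, decorated by $H=H(R)$. The differential of $Q$ has three kinds of terms. It contracts an edge, replaces a non-separating edge by $\Delta$, or cuts off a univalent vertex and applies $\varepsilon$. By (1.1), a term of the last kind cancels the contraction of the same edge.

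*Claim: $Q$ has no cohomology in degree $0$ with $k\ge2$ edges.*

Call a vertex *inessential* if it is bivalent and decorated by $1$. Cycles of inessential vertices have negative degree. For the other graphs, filter first by the number of loops and then by the number of essential vertices. The remaining differential shortens strings of inessential vertices, and the contractions of adjacent edges of a string have opposite signs.

So, before taking coinvariants of finite groups, we get tensor products of complexes with one generator for each possible number $j$ of inessential vertices on a string. There are four cases.

* The ends are distinct and not univalent. The map $j\to j-1$ is an isomorphism for even $j\ge2$, so only $j=0$ survives.
* The ends coincide. The same complex starts at $j=1$ and is acyclic.
* Exactly one end is univalent. The map is an isomorphism for odd $j$, so the complex is acyclic.
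* Both ends are univalent. The map is an isomorphism for even $j\geq2$, so only the one-edge graph survives.

Apart from the one-edge graph, the survivors have only essential vertices, of valence at least two. Their degree is
$$\sum_v\Big(|a_v|-d+\tfrac12(d-1)\operatorname{val}(v)\Big).$$
Each term is positive, because $d\ge4$ and $H^1=0$. This proves the claim.

The component $Y_1$ is $\delta_0$-closed. Replacing $Z'$ by $Z'\vartheta_\lambda$ changes its value on the edge decorated by $a\otimes b$ by $\pm(\varepsilon\rho\otimes\varepsilon\rho)(\lambda\cdot a\otimes b)$. By Poincaré duality we can choose $\lambda$ to make $Y_1$ $\delta_0$-exact. A gauge transformation from $\mathfrak g_1$ then removes it.

Now suppose $Y$ starts with $Y_k$, where $k\ge2$. The Maurer–Cartan equation gives $\delta_0Y_k=0$ and $\delta_1Y_k+\delta_0Y_{k+1}=0$. By the claim,
$$Y_k=\delta_1\xi_{k-1}+\delta_0\xi_k\quad\text{with}\quad\delta_0\xi_{k-1}=0 .$$
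The gauge transformation by $\xi_{k-1}+\xi_k$ removes $Y_k$, since its nonlinear terms involve at least $2k$ edges. These transformations converge. ∎

## 5. Configuration space integrals

### 5.1. The Gaussian propagator

We use the Cartan model of equivariant forms. Let $\Theta_l$ be the $SO(l)$-equivariant Mathai–Quillen Thom form on $\mathbb R^l$ [MQ; BGV, §§1.6, 7.7]. It is closed, has Gaussian decay, is multiplicative for orthogonal sums, and restricts to the Euler polynomial $\mathrm{eu}_l$ at the origin. Let $p_i$ denote the Pontryagin polynomials.

**Lemma 5.1.** *Let $N\subset\mathbb R^k$ have codimension $\kappa$, and put $N_r=\mathrm{diag}(r)N$ for $r\in\mathbb R_{>0}^k$. Integrate $\Theta_l^{\times k}$ along the fibers of the bundle $\mathbb R^l\otimes N_r\subset(\mathbb R^l)^k$ over $\mathbb R^k_{>0}$.*

1. *If $l$ is even or $\kappa=0$, the result is a constant multiple of $\mathrm{eu}_l^\kappa$.*
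2. *If $l$ is odd and $\kappa>0$, the result is divisible by $p_{(l-1)/2}$.*

*Proof.* The Mathai–Quillen form is the Berezin integral of an exponential with three terms: $|x|^2$, $\nabla x$ and the curvature. Restrict it to a subbundle and integrate along the fibers. The fiber differentials use up all odd variables of the subbundle. The remaining Gaussian integral of the second fundamental form supplies the quadratic term in the Gauss equation. So the result is, up to sign, the Euler form of the orthogonal complement with its induced connection.

Here the complement is $\mathbb R^l\otimes N_r^\perp$. Its equivariant curvature is $X\otimes1+1\otimes\mathcal R$, where $X\in\mathfrak{so}_l$ and $\mathcal R$ is the curvature of $N_r^\perp$.

Trivialize $N_r^\perp=\mathrm{diag}(r)^{-1}N^\perp$, and let $h$ be its Gram matrix. Since $\mathrm{diag}(\mathrm dr/r)$ is symmetric, the connection form is $\omega=\frac12h^{-1}\mathrm dh$. Thus $\mathcal R=-\omega^2$, and
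$$\operatorname{tr}\mathcal R^j=\pm\operatorname{tr}\omega^{2j}=0\qquad(j\geq1).$$
Therefore $\det(u+c\mathcal R)=u^\kappa$ for every constant $c$.

By invariance we may take $X$ in the Cartan subalgebra, with rotation numbers $u_i$. Each rotation plane contributes such a determinant. So the Euler form is a constant times $\prod_iu_i^\kappa$, multiplied by $\mathrm{Pf}(\mathcal R)$ if $l$ is odd. The last factor is zero for odd $\kappa$, and $\prod_iu_i^2$ is a multiple of the top Pontryagin polynomial. ∎

Put $m=\lfloor d/2\rfloor$. Let $W$ be the Cartan model $(\mathbb R[\mathfrak{so}_d]\otimes\Omega(S^{d-1}))^{SO(d)}$. **For odd $d$ we work modulo $p_m$ from now on.** This is harmless, since the Chern–Weil form of $p_m$ has degree $2d-2>d$ and so vanishes on $M$.

Let $\psi_0\in W$ be the integral of $\Theta_d$ along rays. Normalize its sign so that $\psi_0$, evaluated on the direction from $w$ to $v$, has integral $1$ over the boundary sphere where $w$ approaches $v$. The antipodal map multiplies $\psi_0$ by $(-1)^d$. Moreover $\mathrm{eu}:=\mathrm d\psi_0$ is the Euler polynomial up to sign.

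For even $d$, adjoin a variable $\beta$ of degree $d-1$ with $\mathrm d\beta=E-\mathrm{eu}$. For odd $d$, put $\beta=0$. Then $\psi=\psi_0+\beta$ satisfies $\mathrm d\psi=E$. For a graph $\gamma\in\Lambda_V$, let $\gamma(\psi)$ be the equivariant form on $F_V$ obtained by evaluating $\psi$ on the direction of each edge.

**Lemma 5.2.** *For $|V|\geq2$, we have $\int_{F_V}\gamma(\psi)=0$ unless $\gamma$ is a single edge with two vertices.*

*Proof.* First use $\psi_0$. If $\gamma$ is disconnected, the integrand is pulled back from a space of smaller dimension.

Suppose $\gamma$ is connected with $k$ edges. The integral is that of $\prod_\ell\Theta_d(r_\ell(x_u-x_v))$ over pairs $(r,x)$, modulo translations of $x$ and the scaling $(r,x)\sim(cr,x/c)$. It converges absolutely. Normalize $\sum r_\ell=1$ and integrate over $x$ first. Lemma 5.1 applies, with $N$ the image of the coboundary map $\mathbb R^V\to\mathbb R^k$. The result has form degree zero in $r$, so its integral over the simplex vanishes unless $k=1$.

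Since $\beta^2=0$, using $\psi$ only adds terms in which one edge is replaced by $\beta$. Such a term can be nonzero only if $\gamma$ is a double edge. That graph is zero for even $d$. ∎

The Chern–Weil map sends $\psi_0$ to an angular form on $\widehat M=\partial C_{\{1,2\}}$. Extend it symmetrically by a cutoff in a collar. The differential of the extension is a Thom form of the diagonal. Correcting by a form on $M\times M$, as in [BC], we obtain a *propagator* $\varphi\in\Omega^{d-1}(C_{\{1,2\}})$ with
$$\mathrm d\varphi=\eta(\Delta),\qquad\varphi_{21}=(-1)^d\varphi_{12},\qquad\varphi|_{\widehat M}=\psi_0+\beta .$$
Here $\beta$ is realized by a form on $M$, which is zero for odd $d$ by antisymmetry.

Substitute $\varphi$ for the edges, apply $\eta$ to the decorations, and interpret $\int_I$ as a fiber integral. Fubini's theorem and Lemma 2.1 give an algebra map $\mathrm{Tw}(U)\to\mathcal A(C_U)$. It is a chain map: by Lemma 5.2, the only boundary terms in Stokes' formula are the residues in (4.1).

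Let $Z_\varphi$ be this map for $U=\emptyset$. We have $Z_{\varphi+\eta(\lambda)}=Z_\varphi\vartheta_\lambda$. By Lemma 4.4 we may and do assume that $Z_\varphi$ is homotopic to $Z_A$.

The system $\mathcal A(C_U)$ is exact. Indeed, by the Künneth and Thom isomorphisms, the long exact sequence of (4.2) is that of the pair
$$\big(\mathrm{Conf}_{U'}(M)\times M,\ \mathrm{Conf}_U(M)\big).\tag{5.1}$$
Lemmas 4.2 and 4.3 and property (F) now give an equivalence of exact systems
$$\mathcal A(C_U)\leftarrow\mathcal G_{Z_\varphi}(U)\leftarrow\cdots\to\mathcal G_{Z_A}(U)\to G_A(U).\tag{5.2}$$
The middle terms come from the homotopies.

### 5.2. Collinear configurations

Put $\widehat A=A\oplus Ay$, with $y^2=0$ and $\mathrm dy=\mu(\Delta)$.

For $1\le i<m$, choose cocycles $\bar p_i\in R$ whose classes on $\widehat M$ are the Pontryagin classes of $M$. **For even $d$ we take $\bar p_{m-1}=0$.** This is possible for $d\ge6$ because $2d-4>d$. It is possible for $d=4$ because $\chi(M)\ge2$, so $H^4(\widehat M;\mathbb R)=0$ by the Gysin sequence. Define
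$$P=R\otimes W\otimes\Lambda(\beta,q_1,\dots,q_{m-1}),\qquad\mathrm dq_i=p_i-\bar p_i,$$
omitting $\beta$ for odd $d$.

Restriction to a pole of $S^{d-1}$ and to its stabilizer $SO(d-1)$ is a quasi-isomorphism from $W$ to
$$\mathbb R[p_1,\dots,p_{m-1}]\quad(d\text{ even}),\qquad\mathbb R[p_1,\dots,p_{m-1},y]/(y^2)\quad(d\text{ odd}).$$
For odd $d$, the element $y=\pm\frac12\mathrm{eu}_{d-1}$ is the image of $\psi_0$. We may divide by $p_m$ here because it is a non-zero-divisor on both sides. For even $d$, the image of $\psi_0$ is zero.

We thus obtain a quasi-isomorphism $P\to\widehat A$, with $\psi\mapsto y$, $p_i\mapsto\rho(\bar p_i)$ and $q_i\mapsto0$. It follows that the inclusion $R\oplus R\psi\subset P$ is a quasi-isomorphism.

There is also a map $P\to\Omega(\widehat M)$, given by $\eta$, the Chern–Weil map, the form $\beta$, and primitives for the $q_i$. It is a quasi-isomorphism by the Gysin sequence.

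For an ordered set $S$ with $|S|\ge2$ and $\gamma\in\Lambda_{S\sqcup I}$, integrate $\gamma(\psi)$ along $F_{S\sqcup I}\to F_S$. Pull the result back to the collinear configurations $S^{d-1}\times L_S$. An invariant form there is determined by its values over a pole, so we obtain
$$J_I(\gamma)\in P\otimes\mathcal A(L_S).$$
By translation invariance, $J_I(\gamma)=0$ if a component of $\gamma$ misses $S$. Also $J_\emptyset(e_{ab})=\psi$ for $a<b$.

**Lemma 5.3.** *If $I\neq\emptyset$, the image of $J_I(\gamma)$ in $\widehat A\otimes\mathcal A(L_S)$ is zero.*

*Proof.* After expanding in $\beta$, we may use $\psi_0$. We may also assume that every component of $\gamma$ meets $S$. Let $\gamma$ have $k$ edges.

Over the pole, the points of $S$ lie on the first axis, and $\Theta_d=\pm\Theta_1\Theta_{d-1}$. Write each $\psi_0$ as an integral along rays. Then integrate first over the transverse coordinates of the points of $I$. Lemma 5.1 applies with $l=d-1$, with $N$ the image of the injective incidence map $\mathbb R^I\to\mathbb R^k$, and with $\kappa=k-|I|$.

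If $d$ is even and $\kappa>0$, the result is divisible by $p_{m-1}$, which maps to zero in $\widehat A$.

Otherwise the result is a multiple of $\mathrm{eu}_{d-1}^\kappa$, which has degree $\kappa(d-1)$. But the total degree of $J_I(\gamma)$ is
$$k(d-1)-d|I|=\kappa(d-1)-|I|<\kappa(d-1).$$
So the result is zero. ∎

### 5.3. The real model

For a chain $\sigma$ as in Section 2.2, put
$$\mathcal E(\sigma)=\mathrm{Tw}([n_0])\otimes_{R^{\otimes(n_0+1)}}P^{\otimes(n_0+1)}\otimes\mathcal A(L_\sigma).$$
We make this a diagram of $B$-algebras. Operators fixing $[n_0]$ act on the last factor. To collapse a cluster $S$, multiply its factors $P$ and use
$$\Psi_S\int_I\alpha=\sum_{I=I'\sqcup I''}\pm\int_{I'}(1\otimes J_{I''})\,c_{S\sqcup I''}\alpha .\tag{5.3}$$
Several clusters are collapsed simultaneously in the same way.

**Lemma 5.4.** *These maps make $\mathcal E$ a contravariant diagram of dg $B$-algebras.*

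*Proof.* Fubini's theorem gives multiplicativity. The maps are $B$-linear because $J$ kills components missing $S$. Formula (2.2), applied to $J$, gives compatibility with composition.

It remains to check differentials. By Lemma 5.2, Stokes' formula for $J_{I''}$ is (4.1) with one extra term for each $w\in I''$, coming from the face where $w$ escapes to infinity. That term requires $w$ to have exactly one edge to the rest of $S\sqcup I''$. It deletes $w$ and this edge, with sign opposite to that of a residue. Faces where several points escape contribute zero, again by Lemma 5.2.

Now differentiate (5.3). The internal differentials, the residues within $S\sqcup I''$, and the residues within the complement of $S\sqcup I''$ add up to $\Psi_SD\int_I\alpha$. Two kinds of terms remain: the residue $\mathrm{res}_{w*}$ for $w\in I'$, and the escape of $w\in I''$. Moving $w$ from $I'$ to $I''$ matches these terms with opposite signs. ∎

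**Theorem 5.5.** *The semisimplicial CDGAs $\mathcal K_\bullet(A)\otimes\mathbb R$ and $A_{PL}(\mathcal C^\bullet)\otimes\mathbb R$ are equivalent.*

*Proof.* Let $\mathcal E_Z$ be the base change of $\mathcal E$ along $Z$. Consider the zigzag
$$\mathcal A(X_\sigma)\leftarrow\mathcal E_{Z_\varphi}(\sigma)\leftarrow\cdots\to\mathcal E_{Z_A}(\sigma)\to\mathcal K_{n_0}(A)\otimes\mathcal A(L_\sigma)\leftarrow\mathcal K_{n_0}(A).$$

The first map is integration, combined with $P\to\Omega(\widehat M)$. It is natural in $\sigma$ by (2.2), since restriction to $\partial_S$ is described by $c_S$ and the Chern–Weil map commutes with fiber integration. The middle maps come from the homotopies between $Z_\varphi$ and $Z_A$.

The next map is given by Lemma 4.2 and $P\to\widehat A$. By Lemma 5.3, it kills all terms of (5.3) with $I''\ne\emptyset$. The remaining term keeps all internal vertices. It sends $e_{ab}$ to $y$ when $a<b$ lie in one cluster, which is the rule for the faces of $\mathcal K_\bullet(A)$. So this map is natural too.

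By (F), we may replace $P$ by $R\oplus R\psi$ when computing cohomology. Then (5.2), the Gysin sequences of the $n_0+1$ sphere bundles, and the contractibility of $L_\sigma$ show that all the maps are quasi-isomorphisms.

Finally, Lemma 2.1 and the de Rham theorem give a natural equivalence $\mathcal A(X_\sigma)\simeq A_{PL}(\mathcal C^{n_0})\otimes\mathbb R$. We conclude by the last paragraph of Section 2.2. ∎

## 6. Descent to the rationals

Let $V,V'$ be finite-dimensional rational vector spaces. An isomorphism $\phi:V_{\mathbb R}\to V'_{\mathbb R}$ is *quasi-rational* if it matches rational filtrations of $V$ and $V'$ and $\operatorname{gr}\phi$ is rational.

Triples $(V,V',\phi)$ form an abelian category, whose morphisms are pairs of rational maps commuting with $\phi$. The quasi-rational triples are those whose composition factors are all isomorphic to $(\mathbb Q,\mathbb Q,\mathrm{id})$. So they are closed under subquotients and extensions.

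**Lemma 6.1.** *Let $X,Y$ be minimal Sullivan algebras of finite type over $\mathbb Q$. If an isomorphism $f:X_{\mathbb R}\to Y_{\mathbb R}$ is quasi-rational on cohomology in every degree, then $X\cong Y$.*

*Proof.* Choose filtrations as in the definition. Let $X(k)$ be the subalgebra generated in degrees $\le k$. It is finitely generated and has the same cohomology as $X$ through degree $k$.

Let $\mathcal T_k$ be the $\mathbb Q$-variety of isomorphisms $X(k)\to Y(k)$ which preserve the filtrations and induce $\operatorname{gr}H(f)$ through degree $k$. It has a real point. So it is a torsor under the algebraic group of automorphisms of $X(k)$ acting trivially on $\operatorname{gr}H^{\le k}$.

This group is unipotent (compare [Su, §6]). Indeed, a semisimple element acts trivially on $H^{\le k}$. Choose eigenvectors as generators, ordered so that the differential of each involves only earlier ones. The first generator with eigenvalue $\neq1$ would have zero differential. By minimality it would give a nonzero cohomology class which is not fixed.

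For fixed $k$, the images of the maps $\mathcal T_l\to\mathcal T_k$ stabilize. The stable images are torsors under unipotent groups, and they form a tower of surjections whose fibers are again such torsors. Every torsor under a unipotent group over $\mathbb Q$ has a rational point. So we can choose a compatible sequence of rational isomorphisms $X(k)\cong Y(k)$. ∎

Minimal algebras are cofibrant among $\mathbb Z$-graded CDGAs. Hence an equivalence over $\mathbb R$ induces an isomorphism of real minimal models with the same effect on cohomology.

*Proof of Theorem 1.4.* The equivalence (5.2) is compatible with the long exact sequences of (4.2). For $G_A$ this sequence is defined over $\mathbb Q$. For $\mathcal A(C_U)$ it is the sequence of the pair (5.1), which is also defined over $\mathbb Q$. By induction on $|U|$, (5.2) is quasi-rational on cohomology. Apply Lemma 6.1. ∎

*Proof of Theorem 1.1.* By (S2) and Section 2.1, the homotopy colimit of $A_{PL}(\mathcal C^\bullet)$ is a rational model of the knot space. So Theorem 5.5 gives an equivalence
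$$\mathcal K(A)\otimes\mathbb R\simeq A_{PL}(\mathrm{Emb}(S^1,M))\otimes\mathbb R .$$

The Gysin sequences of the sphere bundles are rational on both sides. By the preceding proof, the isomorphisms $H(\mathcal K_n(A))_{\mathbb R}\cong H^*(\mathcal C^n;\mathbb R)$ are therefore quasi-rational.

The spectral sequences of the skeleton filtrations of the two homotopy colimits are defined over $\mathbb Q$, and the equivalence identifies them over $\mathbb R$. So in each degree the resulting triple is a finite extension of subquotients of quasi-rational triples. Lemma 6.1 finishes the proof. ∎

*Proof of Theorem 1.2 (2).* For formal $M$, take $A=H$ in Theorem 1.1. This gives the algebra isomorphism. The $E_2$-page and the abutment then have the same finite dimension in each total degree, so all later differentials vanish. ∎

## 7. Examples

### 7.1. Odd spheres

For $M=S^d$ with $d$ odd, the element $\Delta_{12}\in\mathcal K_2(H)$ is degenerate. The alternating sum of the faces of $g_{12}$ is $g_{01}-y_1+g_{10}=-y_1$. So $g_{12}$ and $y_1$ cancel in $\mathcal K(H)$. These are the two classes whose presence on Moriya's $E_2$-page forces the non-collapse in [Mo, Proposition 7.2].

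### 7.2. Four-manifolds

*Proof of Corollary 1.3.* Simply connected closed $4$-manifolds are formal. The Poincaré algebra $H\otimes\mathbb C$ depends only on $b$. Hence so does the complexified minimal model of $\mathcal K(H)$, which gives the first assertion.

Let $b\geq1$, let $a,a'$ range over $H^2$, and let $\varpi\in H^4$ satisfy $\varepsilon(\varpi)=1$. Write $\bar\Delta$ for the component of $\Delta$ in $H^2\otimes H^2$. The complex $\mathcal K(H)$ splits by the second degree $q$ of the bigrading. Its nondegenerate monomials of total degrees $1$ and $2$ are as follows.

| $q$ | degree 1 | degree 2 |
|---|---|---|
| 2 | $a_1$ | $a_0$ |
| 4 | $g_{12}$ | $a_1a'_2,\ y_1,\ g_{01}$ |
| 6 | | $a_1g_{23},\ a_2g_{13},\ a_3g_{12}$ |
| 8 | | $g_{12}g_{34},\ g_{13}g_{24},\ g_{14}g_{23}$ |

For $q=2$ the differential is zero. This contributes $b$ to the second Betti number.

For $q=4$, the differentials are, up to sign,
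$$a_1a'_2\mapsto a_0a'_1+a'_0a_1-(aa')_1,\qquad y_1\mapsto\chi(M)\varpi_1,\qquad g_{01}\mapsto\bar\Delta_{01}+\varpi_1 .$$
This map has rank $\binom{b+1}2+1$ on a space of dimension $b^2+2$. The differential of $g_{12}$ is nonzero. So this part contributes $\binom b2$.

For $q=6$ the differential is injective. The first and third types of monomials are detected by the terms $a_1y_2$ and $y_1a_2$, and the second type is then detected by $a_1g_{02}$.

For $q=8$ it is also injective, because it contains the independent terms $\bar\Delta_{ij}g_{kl}$.

The total is $b+\binom b2=\binom{b+1}2$. ∎
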